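# Scaling Limits of Internal Aggregation Without Harmonic Martingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Internal DLA grows a cluster by adding a boundary site drawn from harmonic measure. We study the processes obtained by raising harmonic measure to an arbitrary power $\eta>0$, or by using any other monotone homogeneous growth rule. In general these have neither the abelian property nor the harmonic martingales of internal DLA. We prove that, in every dimension and for point or extended sources, they converge at a polynomial rate to an anisotropic Hele-Shaw flow. The flow may develop singularities and change topology. For one point source we obtain a shape theorem, and we show that the limit shape is convex, has $C^1$ boundary, and has no facets.

## 1 Introduction

Internal diffusion-limited aggregation (IDLA) is a random increasing sequence of sets $A(n)\subset\mathbb Z^d$. Let $\omega_A(x)$ be the probability that a simple random walk from the origin first leaves $A$ at $x$. Starting from $A(1)=\{0\}$, one adds the site $x$ to $A(n)$ with probability $\omega_{A(n)}(x)$. Meakin and Deutch [MD] introduced this process to describe the smoothing of a surface by a diffusing reagent.

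Its large-scale behavior is well understood. Lawler, Bramson, and Griffeath [LBG] proved that the cluster approaches a ball. Its fluctuations are at most logarithmic [JLS1, AG], and their averages are Gaussian [JLS2]; see [BSY] for cylinders. For extended sources, Levine and Peres [LP] identified the scaling limit, a Hele-Shaw flow. For smooth planar flows, Darrow obtained a polynomial rate [D1] and then Gaussian fluctuations [D2].

This theory rests on two exact properties. Particles can be released in any order [DF], and $\sum_{A(n)}h-nh(0)$ is a martingale for every discrete harmonic function $h$. Stable Laplacian fronts are nevertheless expected to form a universality class [KrM], so one wants to know what survives without these properties. The basic example is the internal version of the *dielectric breakdown model* [NPW],
$$\mathbb P\big[A(n+1)=A(n)\cup\{x\}\mid A(n)\big]\ \propto\ \omega_{A(n)}(x)^\eta .\tag{1.1}$$
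This is IDLA when $\eta=1$ and the Eden model when $\eta=0$. For other $\eta$, both exact properties are lost. The subadditivity behind Richardson's shape theorem for the Eden model [R] is lost as well, since each rate depends on the whole cluster.

In this paper we prove a quantitative scaling limit for every $\eta>0$, and for a much wider class of rules (Theorem 3.1). We deduce that (1.1) has a convex $C^1$ limit shape, which is strictly convex in the plane (Theorem 3.2). To our knowledge, existence of the shape was not known for any positive $\eta\ne1$. At $\eta=0$, strict convexity and differentiability were announced only recently, for the planar bond model [O].

There are several neighboring results. For external dielectric breakdown, growth bounds are known on the lattice [LS], and disk limits are known for regularized conformal models [NST]. Bubeck and Gwynne [BG] treat Eden growth with deterministic weights. Hele-Shaw flow has been homogenized in static random media through an obstacle problem [KM], and in periodic space-time media without one [P]. Feldman and Smart [FS] study a deterministic lattice free boundary problem whose limit does have facets.

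Our proof has three main parts.

1. We prove a Harnack inequality for arrival times, which shows that no piece of a flat front stalls for long. A martingale argument of Aldous [A], in the spirit of Kesten [Ke], then gives concentration.
2. We show that the motion of a flat front is essentially determined locally.
3. We compare two resolutions by doubling variables, as in the theory of viscosity solutions; compare [Ki, CS]. The midpoint of the doubled variables supplies a single test domain for both processes, so jumps of the pressure at collisions cause no difficulty.

Section 2 gives background, and Section 3 states the results. Section 4 treats flat fronts. Sections 5 and 6 prove the two theorems, and the Appendix proves preliminary speed bounds.

## 2 Background on lattice growth processes

Fix $d\ge2$ and $\eta>0$. We write $B(y,r)$ for an open Euclidean ball, or for its lattice points, and $D^r$ for the open $r$-neighborhood of $D$. For $U\subset\mathbb Z^d$, let $\partial U$ be the outer vertex boundary and $\bar U=U\cup\partial U$. On the lattice, $\Delta f(x)=\sum_{x'\sim x}(f(x')-f(x))$. An event holds *with overwhelming probability* (w.o.p.) in $L$ if it fails with probability $O(L^{-J})$ for every $J$.

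**Definition 2.1.** A *rule* is a Borel function $F:[0,\infty)^{2d}\to[0,\infty)$ that is nondecreasing in each variable, positive away from $0$, and homogeneous of degree $\eta$. We write $F_x(p)$ for $F$ evaluated at the values of $p$ on the neighbors of $x$.

Every rule satisfies $c(\max a_i)^\eta\le F(a)\le C(\max a_i)^\eta$. Examples are $(\sum a_i)^\eta$ and $\sum a_i^\eta$. Either may be multiplied by a positive sticking probability that increases with the set $\{i:a_i>0\}$ of occupied neighbors.

**Definition 2.2.** A *source* is a compact set $D_0\subset\mathbb R^d$ with a probability measure $\mu$, of one of two kinds:

1. $D_0$ is finite and is the support of $\mu$.
2. $D_0$ is the closure of a bounded open set with $C^2$ boundary. The measure $\mu$ has compact support in that open set and charges each component.

**Definition 2.3.** Let $\mu_m$ be the image of $\mu$ under $x\mapsto\lfloor mx\rfloor$. The *pressure* of a cluster $A$ is the solution of $\Delta p=-m^{d-1}\mu_m$ on $A$ with $p=0$ off $A$. The *aggregation process at resolution $m$* starts from $\{\lfloor mx\rfloor:x\in D_0\}$, and each vacant site $x$ joins at rate $F_x(p)$. We write $\tau(x)$ for the time at which $x$ joins, and we set
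$$T_m(x)=\tau(\lfloor mx\rfloor)/m .$$

At a vacant site, $\sum_{x'\sim x}p(x')$ is $m^{d-1}$ times the harmonic measure seen from $\mu_m$. Thus the rates are bounded and there is no explosion. For $F=(\sum a_i)^\eta$ and $\mu=\delta_0$, the jump chain is (1.1).

We drive all processes by a Poisson process $\Pi$ on $\mathbb Z^d\times\mathbb R\times(0,\infty)$. Its intensity $\lambda$ is $1$ unless stated otherwise. The last coordinate of a point is its *mark*.

**Definition 2.4.** A *growth* in a finite set $U$ is a nondecreasing family of functions $p_t:\bar U\to[0,\infty)$ with two properties. First, $p_t$ is harmonic on $A_t=\{x\in U:p_t(x)>0\}$. Second, a vacant $x\in U$ joins at time $t$ exactly when $\Pi$ has a point $(x,t,\xi)$ with $\xi<F_x(p_{t-})$.

For large $m$, the aggregation process is a growth in any finite set that carries no source. We use three elementary facts.

*Comparison.* If $A_s\subset A'_s$, and $p\le p'$ on $\partial U$ during $[s,t)$, then $A_t\subset A'_t$. Indeed, before a first violation the maximum principle gives $p\le p'$, so a point that adds a site to $A$ also adds it to $A'$.

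*Scaling.* The map $(x,t,\xi)\mapsto(x-y,\,v(t-s),\,q^{-\eta}\xi)$ turns a growth $p$ into a growth $p/q$. It multiplies the intensity by $q^\eta/v$.

*Chains.* Fix a site and a time interval of length $t$. Consider $k$ points of $\Pi$ with decreasing times in this interval and marks at most $\xi$. Require that the first lies at the given site and that consecutive sites are at most $r\ge1$ apart. By a first moment bound, such a chain exists with probability at most
$$(Cr^d\lambda\xi t/k)^k.\tag{2.1}$$

We also use the standard asymptotics of the lattice Green function. The following estimates come from Harnack's inequality and gambler's ruin [LL].

- **(H1)** If $p\ge0$ is harmonic in $B(y,\rho)$ and $\rho\ge1$, then $p(x)\ge c\,p(y)(\rho+1-|x-y|)/\rho$ there.
- **(H2)** Suppose $0\le p\le P$ is subharmonic in $B(y,r)$ and vanishes on $B(y,\rho)$, where $r/4\le\rho\le r/2$. Then $p(x)\le C(P/r)(|x-y|-\rho+1)_+$.
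- **(H3)** A walk started within distance $a\ge1$ of a half-space travels distance $r$ before entering it with probability at most $Ca/r$.

The next lemma is proved in the Appendix. It is important that its constants contain no logarithms.

**Lemma 2.5 (Speed bounds).** *There are $c,C>0$ such that, for each $J$, the following holds w.o.p. in the integer $r$. Let $|y|,|s|,q,1/q\le r^J$, and let $p$ be any growth in $B(y,2r)$ from time $s$ on.*

*(a) If $p_s(y)\ge qr$, then $B(y,r)$ is full by time $s+Crq^{-\eta}$. The same conclusion holds if instead $y$ is occupied and carries a point source of strength at least $qr^{d-1}$.*

*(b) If $B(y,r)$ is vacant at time $s$, $y\in A_t$, and $p_t\le qr$ on $\bar B(y,r)$, then $t-s\ge crq^{-\eta}$.*

## 3 Main results

For a bounded open set $\Omega\supset D_0$, let $w[\Omega]$ be the Green potential of $\mu$, so that $-\Delta w[\Omega]=\mu$ in $\Omega$. We extend it by zero and take the upper semicontinuous version. The limiting domains $\{T<t\}$ will move with normal velocity
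$$V=\chi(\nu)\,|\nabla w_t|^\eta,\qquad w_t=w[\{T<t\}],\tag{3.1}$$
where $\nu$ is the outer normal.

The pressure can jump when fronts collide, so we also put $w_{t+}=\inf_{s>t}w_s$. We call $T$ a *viscosity solution* of (3.1) if the following holds for all $x_0\notin D_0$, unit vectors $\nu$, and $v,q>0$. Here $t=T(x_0)$ and $z=(x_0-x)\cdot\nu$, and the hypotheses concern $x\to x_0$.

- **(V1)** If $T\ge t-z/v-O(|x-x_0|^2)$ and $w_{t+}\le qz_++o(|x-x_0|)$, then $v\le\chi(\nu)q^\eta$.
- **(V2)** If $T\le t-z/v+O(|x-x_0|^2)$ and $w_t\ge qz-o(|x-x_0|)$, then $v\ge\chi(\nu)q^\eta$.

**Theorem 3.1.** *For every rule, there are $\gamma>0$ and a positive Hölder continuous function $\chi$ on the unit sphere with the following property. For every source, there is a deterministic continuous function $T:\mathbb R^d\to[0,\infty)$ such that, for every bounded set $B$,*
$$\sup_B|T_m-T|\le m^{-\gamma}\qquad\text{w.o.p. in }m.$$
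*The function $T$ vanishes exactly on $D_0$, tends to infinity at infinity, and is a viscosity solution of (3.1).*

No regularity of the flow is assumed. For a single point source we can say more.

**Theorem 3.2.** *For any rule, let $A(n)$ be the cluster of $n$ sites grown from a point source at the origin. There are $\gamma>0$ and a deterministic convex body $\mathcal K$ of unit volume, with $0$ in its interior, such that almost surely, for all large $n$,*
$$(1-n^{-\gamma})\,n^{1/d}\mathcal K\cap\mathbb Z^d\ \subset\ A(n)\ \subset\ (1+n^{-\gamma})\,n^{1/d}\mathcal K .$$
*The boundary of $\mathcal K$ is $C^1$ and contains no relatively open piece of a hyperplane. In particular, $\mathcal K$ is strictly convex when $d=2$.*

## 4 The speed of a flat front

Given a site $y$ and a unit vector $\nu$, write $z(x)=(y-x)\cdot\nu$. Sets such as $\{z\ge L\}$ are always intersected with the ball under discussion. This section proves that every nearly flat front has the same speed.

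**Proposition 4.1.** *There are $\alpha,K,C,\varepsilon_0>0$ and a positive Hölder function $\chi$ such that, for each $J$, the following holds w.o.p. in $L$. Let $|y|,|s|,q,1/q\le L^J$, $\ell\ge L^{3K}$, and $0<\varepsilon\le\varepsilon_0$. Let $\nu$ be any unit vector, and let $p$ be any growth in $B(y,\ell)$ from time $s$ on. Put $\zeta(x)=\varepsilon|x-y|^2/\ell$ and $t=\tau(y)$.*

*(i) If $A_s\subset\{z\ge L-\zeta\}$, $A_t\subset\{z\ge-\zeta\}$, and $p_t\le q(z_++\varepsilon\ell)$, then*
$$t-s\ge(1-C\varepsilon-CL^{-\alpha})\frac{L}{\chi(\nu)q^\eta}.$$

*(ii) If $A_s\supset\{z\ge L+\zeta\}$ and $p_s\ge q(z-\varepsilon\ell)$, then*
$$t-s\le(1+C\varepsilon+CL^{-\alpha})\frac{L}{\chi(\nu)q^\eta}.$$

Set
$$K_0=1+3/\eta,\qquad K=(d+1)(K_0+6)+2\eta+3,\qquad W=L^K,\qquad R=W^2 .$$
The *reference process* starts from $B(0,R)$ at time $0$. It has a point source at the origin whose strength is the area of the sphere of radius $R$. If $B(0,R)\subset A\subset B(0,R+r)$ with $r\le W$, the Green function asymptotics give
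$$R-|x|-C\le p(x)\le(R+r+C-|x|)_+\qquad\text{for }\big||x|-R\big|\le2W.\tag{4.1}$$

Apply Lemma 2.5(a) at sites of depth about $r$ in the initial ball. Apply Lemma 2.5(b) at the first occupied site outside $B(0,R+r)$. We find that w.o.p., for all $\sqrt L\le r\le L^2$,
$$\tau\le C_1r\ \text{ on }B(0,R+r),\qquad \tau\ge r/C_1\ \text{ off }B(0,R+r).\tag{4.2}$$
Let $y_\nu=\lfloor(R+L)\nu\rfloor$, $t_L=2C_1L$, and $\mathcal R=B(0,R+L\log L)$. By (4.2), w.o.p. the cluster at time $t_L$ contains every $y_\nu$, and it lies in $\mathcal R$ together with its boundary.

**Lemma 4.2.** *For some $\alpha\in(0,1/20]$, w.o.p. all neighbors $x,x'\in\mathcal R$ satisfy $|\tau(x)-\tau(x')|\le L^{1-3\alpha}$.*

*Proof.* If $|x|\le R+L^{3/4}$, use (4.2). Otherwise take a dyadic $r\in[L^{1/2},L^{2/3}]$, so that $B(x,2r)$ is initially vacant. Let $\operatorname{osc}(r)$ be the oscillation of $\tau$ on $B(x,r)$. Let $y$ be the first site of this ball to join, and put
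$$\sigma=\tau(y)-\min_{B(x,2r)}\tau\ \le\ \operatorname{osc}(2r)-\operatorname{osc}(r).$$
Choose $q$ with $crq^{-\eta}=\sigma+2$, where $c$ is the constant of Lemma 2.5(b). The ball $B(y,r)$ is vacant at some time at most $\sigma+1$ before $\tau(y)$. Hence some $y'\in\bar B(y,r)$ has $p_{\tau(y)}(y')>qr$.

By Lemma 2.5(a), the ball $B(y',4r)\supset B(x,r)$ is full by time $\tau(y)+C(\sigma+2)$. Thus $\operatorname{osc}(r)\le C(\sigma+2)$, and
$$\operatorname{osc}(r)\le\frac{C}{C+1}\operatorname{osc}(2r)+2 .$$
At the largest scale, the oscillation is $O(L\log L)$ by (4.2). Iterating over about $\frac16\log_2L$ scales proves the claim. ∎

Define $\theta_L(\nu)=\mathbb E\,\tau(y_\nu)$. The next proof is a stopped version of the argument in [A, Sections 1.1–1.2].

**Lemma 4.3.** *W.o.p., $|\tau(y_\nu)-\theta_L(\nu)|\le L^{1-\alpha}$ for all $\nu$. In particular, $cL\le\theta_L(\nu)\le CL$.*

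*Proof.* Let $\mathbb E_A$ refer to the reference process restarted from a reachable state $A$. By comparison, (4.2), and repeated trials, $\mathbb E_A\tau(x)\le L^2$ for all $x\in\mathcal R$.

Put $b=2L^{1-3\alpha}$. Let $S$ be the first time at which the current cluster $A$ has a boundary site $x$ with $x\notin\mathcal R$ or $\mathbb E_A\tau(x)>b$. If $x\in\mathcal R$ and $\mathbb E_A\tau(x)>b$, the Markov property gives
$$\mathbb P_A[\tau(x)>b/2]\ge b/(2L^2).$$
Such a delay violates the conclusion of Lemma 4.2. By the strong Markov property, $S>t_L$ w.o.p.

Let $H(A)=\mathbb E_A\tau(y_\nu)$. Waiting for $x$ to join and then using comparison gives
$$0\le H(A)-H(A\cup\{x\})\le\mathbb E_A\tau(x).$$
First-step analysis gives $\sum_{x\in\partial A}F_x(p)\,(H(A)-H(A\cup\{x\}))=1$ when $y_\nu\notin A$. Stop the martingale $t+H(A_t)$ at $\tau(y_\nu)\wedge S\wedge t_L$. Its jumps are then at most $b$, and its predictable quadratic variation is at most $bt_L$. By Freedman's inequality [F], a deviation of size $a=L^{1-\alpha}$ has probability at most
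$$2\exp\Big(-\frac{a^2}{2b(t_L+a)}\Big)\le2e^{-cL^\alpha}.$$
There are polynomially many sites $y_\nu$, so a union bound finishes the proof. ∎

To localize, we must turn small additive errors in the pressure into small relative errors.

**Lemma 4.4.** *W.o.p., every occupied site of the reference process has pressure at least $L^{-K_0}$ up to time $t_L$.*

*Proof.* Sites of the initial ball have pressure at least $c$. Every later site has a *parent*, a neighbor that was occupied before it. The pressure at an occupied site is at least $1/(2d)$ times the pressure at any neighbor.

Suppose an occupied site has pressure below $L^{-K_0}$, and let $k=\lfloor\log L/\log2d\rfloor$. This site, its first $k-1$ ancestors, and their neighbors then have pressure at most $L^{-3/\eta}$. So these $k$ sites lie outside the initial ball and joined with marks at most $CL^{-3}$. By (2.1), this has probability at most $(CL^{-2})^k$. Sum over the sites of $\mathcal R$. ∎

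**Lemma 4.5 (Locality).** *Fix $y$. W.o.p., the following holds for all $\nu$, all $\kappa\in[\frac12,1]$, and all growths $p,p'$ in $B(y,W)$ on an interval $[s,t]\subset[0,L^2]$. Suppose that $A_s\subset A'_s$, that*
$$p\le\kappa(z+2L^2)_+,\qquad p'\ge\kappa(1+1/L)(z-2L^2),$$
*and that $\max(p,p')\ge L^{-K_0}$ at sites occupied in both growths. Then $y\in A_t$ implies $y\in A'_t$.*

*Proof.* Call a site of $A\setminus A'$ a *discrepancy*. It satisfies $|z|\le2L^2$, so it joined $A$ with a mark at most $CL^{2\eta}$. Put $r=L^{K_0+6}$. We claim that a discrepancy cannot appear at a site $x$ with $B(x,r)\subset B(y,W)$ unless $B(x,r)$ already contains one.

Suppose that ball contains none. Then $f=p-p'/(1+1/L)$ is harmonic on $A\cap B(x,r)$, nonpositive on the rest of $B(x,r)$, and at most $4L^2$. Since $A\subset\{z>-2L^2\}$, (H3) gives
$$f(x')\le CL^4/r=CL^{-K_0-2}\qquad\text{for }x'\sim x.$$
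If $p(x')>p'(x')$, then $x'$ is occupied in both growths, and
$$f(x')\ge p(x')/(L+1)\ge L^{-K_0}/(L+1).$$
This is a contradiction. So $F_x(p)\le F_x(p')$, which proves the claim.

A discrepancy at $y$ therefore produces a chain of $k=\lfloor W/2r\rfloor$ points with steps at most $r$. By (2.1) and our choice of $K$, this has probability at most $(Cr^dL^{2\eta+2}/k)^k\le e^{-k}$. ∎

**Lemma 4.6.** *For each $J$, the following holds w.o.p. for all $|y|,|s|,q,1/q\le L^J$, all $\nu$, and all growths in $B(y,W)$ from time $s$ on.*

*(i) If $A_s\subset\{z\ge L+\sqrt L\}$ and $p_{\tau(y)}\le q(z+L^2)_+$, then $q^\eta(\tau(y)-s)\ge\theta_L(\nu)-CL^{1-\alpha}$.*

*(ii) If $A_s\supset\{z\ge L-\sqrt L\}$ and $p_s\ge q(z-L^2)$, then $q^\eta(\tau(y)-s)\le\theta_L(\nu)+CL^{1-\alpha}$.*

*Proof.* Choose an integer power $q_1$ of $1+1/L$ so that $q_1/q$ in case (i), or $q/q_1$ in case (ii), lies in $[1+1/L,(1+1/L)^2]$. Round $s$ to $s_1\in q_1^{-\eta}\mathbb Z$, downward in (i) and upward in (ii).

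Apply the scaling with pressure factor $q_1$, $v=q_1^\eta$, and time origin $s_1$. This preserves the intensity. With the rescaled points, run a reference process translated so that $y_\nu$ lies at $y$. There are polynomially many choices of $(y,y_\nu,q_1,s_1)$, so we may assume (4.2) and Lemmas 4.3–4.5 for all of them.

In $B(y,W)$, the initial reference cluster lies between $\{z\ge L+C\}$ and $\{z\ge L-C\}$. By (4.1), its pressure lies between $z-2L^2$ and $(z+2L^2)_+$ up to time $t_L$. Apply Lemma 4.5 from the later of the two starting times. In case (i), the reference process is the upper growth and $\kappa=(1+1/L)^{-1}$. In case (ii), it is the lower growth and $\kappa=1$. Lemma 4.3 now gives both bounds. ∎

*Proof of Proposition 4.1, Step 1.* We first construct $\chi$. Let $L^{5/4}\le L'\le L^{3/2}$ and $|\nu-\nu'|\le L^{-K-1}$. Run the reference process at scale $L'$, let $y$ be its target in direction $\nu'$, and put $z=(y-x)\cdot\nu$.

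In $B(y,LW)$, the initial cluster lies between $\{z\ge L'+C\}$ and $\{z\ge L'-C\}$. W.o.p., until $y$ is reached, we have in this ball
$$z-L'-C\le p\le(z+L'\log L'+C)_+ .$$
So the pressure hypotheses of Lemma 4.6 hold with $q=1$: for (i) at all centers with $z\le L'+C$, and for (ii) at all centers with $z\ge-L$.

Apply that lemma repeatedly, shrinking the ball by $W$ each time. In time $\theta_L(\nu)-2CL^{1-\alpha}$, a half-space containing the cluster advances by at most $L+\sqrt L$. In time $\theta_L(\nu)+CL^{1-\alpha}$, a full half-space advances by at least $L-\sqrt L$. Only $O(\sqrt L)$ steps are needed to reach $y$. Together with Lemma 4.3 at scale $L'$, this yields
$$\big|\theta_{L'}(\nu')/L'-\theta_L(\nu)/L\big|\le CL^{-\alpha}.\tag{4.3}$$

Every scale above $L^2$ can be reached from $L$ by such steps, and the errors sum to $O(L^{-\alpha})$. Hence there is a function $\chi$, bounded above and away from zero, with
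$$\theta_L(\nu)/L=1/\chi(\nu)+O(L^{-\alpha}).$$
By (4.3), it is Hölder with exponent $\alpha/(K+1)$.

*Step 2.* Now we pass from $B(y,\ell)$ to the smaller ball $B(y,2W)$, on which $\zeta\le1$. The discrete and continuous Laplacians agree on quadratics, so
$$\psi=(|x-y|^2-dz^2)/\ell+2dz$$
is discrete harmonic. On $\bar B(y,\ell)$ we have $\varepsilon\psi=\zeta+\varepsilon a(x)z$ with $0\le a\le4d$.

For (i), let $\phi=z+3\varepsilon\psi+4$. Sites in or next to $A_t$ satisfy $z\ge-\zeta-2$, so $\phi\ge z_++\zeta$ there if $\varepsilon_0$ is small. Since $\zeta\ge\varepsilon\ell$ on $\partial B(y,\ell)$, the maximum principle gives $p_t\le q\phi$ on $A_t$. Thus $p_t\le(1+C\varepsilon)q(z+C)_+$ on $B(y,2W)$. Apply Lemma 4.6(i) at scale $L-3\sqrt L$.

For (ii), let $\phi=z-3\varepsilon\psi-L$, so that $\phi\le z_+-\zeta-L$. Then $q\phi\le p_s$ at vacant sites and on $\partial B(y,\ell)$, and hence everywhere. Thus $p_s\ge(1-C\varepsilon)q(z-L^2)$ on $B(y,2W)$. Apply Lemma 4.6(ii) at scale $L+3\sqrt L$. ∎

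## 5 Proof of Theorem 3.1

In this section we divide lengths, times, and pressures by $m$. Clusters lie in $m^{-1}\mathbb Z^d$, and $u$ denotes the rescaled pressure. Slopes and speeds are unchanged.

**Lemma 5.1.** *Let $\Omega$ be open, contain $D_0^\delta$, and lie in a fixed ball. Let $C/m\le h\le\delta/4\le1$, and put $E=C\delta^{-d}h^{-4}m^{-1}$. The pressure $u$ of a finite set $A$ containing the support of the discrete source satisfies the following at sites outside $D_0^\delta$.*

*(i) If $A^h\subset\Omega$, then $u\le w[\Omega]+E$.*

*(ii) If $A$ contains all sites of $\Omega^h$, then $u\ge w[\Omega]-E$.*

*Proof.* Let $N$ and $N_m$ be the continuous and discrete whole-space potentials of the source. When $d=2$, match their additive constants. Then $|N_m-N|\le C\delta^{-d}/m$ outside $D_0^{\delta/2}$.

The function $H=N-w[\Omega]$ is superharmonic, harmonic in $\Omega$, and $O(\delta^{-d})$ on bounded sets. Mollify it radially at scale $h/4$ to get a superharmonic $\tilde H\le H$. This agrees with $H$ at distance more than $h/4$ from $\partial\Omega$, and its two Laplacians differ by $O(E)$. Put $f=N_m-\tilde H$.

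In (i), enlarge $A$ by the sites of $D_0^{\delta/2}$. Then $u-f$ has discrete Laplacian $O(E)$ on $A$ and is at most $O(E)$ on $\partial A$. In (ii), shrink $A$ to the sites of $\Omega^h$. Then $f-u$ has discrete Laplacian at least $-O(E)$ on $A$ and is $O(E)$ on $\partial A$. The maximum principle gives both claims after enlarging $C$. ∎

*Proof of Theorem 3.1, Step 1.* We first collect some a priori bounds. Fix a time $t_*$, and put $L=m^{1/(6K)}$. Call a realization *good* if, for a large fixed $J$, it satisfies Proposition 4.1 at scale $L$ and Lemma 2.5 at all lattice radii at least $m^{1/3}$. Realizations are good w.o.p. The remaining arguments are deterministic statements about good realizations.

First,
$$T_m\le Cr\quad\text{on }D_0^r,\qquad m^{-1/2}\le r\le c.\tag{5.1}$$
For point sources this is Lemma 2.5(a). For extended sources, Harnack's inequality and (H1) give $u\ge cr$ at depth $r$ inside $D_0$, and Lemma 2.5(a) applies there.

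Next, fix $r>0$. Once $D_0^r$ is full, $u\ge c(r)$ on $D_0^{0.95r}$. Applying Lemma 2.5(a) with radius $0.3r$ at distance $0.9r$ from $D_0$ fills $D_0^{1.1r}$ in bounded time. So $T_m$ is uniformly bounded on bounded sets.

Finally, apply Lemma 2.5(b) with radius $r/2$ at the first occupied site outside $D_0^r$. The pressure in that ball is at most a constant $C(r)$, which stays bounded for $r\ge1$. Hence $T_m\ge c(r)>0$ outside $D_0^r$, and $c(r)\to\infty$ as $r\to\infty$. In particular, up to time $t_*$ the cluster lies in a fixed ball, and $u\le C\delta^{-d}$ outside $D_0^\delta$.

*Step 2.* Now we compare good realizations at resolutions $m$ and $m'\in[m/2,2m]$. Set
$$\delta=m^{-\gamma},\qquad\ell=m^{-1/20},\qquad h=\ell^2,\qquad\Phi(r)=(r/\delta^3)^{2+\eta}.$$
Below, exponents denoted by $C$ depend only on $d$ and $\eta$. We take $\gamma$ so small that $L^{-\alpha}\le\delta^2$ and that $\ell^{1/100}\le\delta^C$ for each such exponent.

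Let $\tilde T$ equal $0$ on $D_0^{2\delta}$ and $T_m$ elsewhere. We claim that
$$M:=\max_{x\in m^{-1}\mathbb Z^d,\ y\in m'^{-1}\mathbb Z^d}\Big[T_{m'}(y)\wedge t_*-(1+\delta)\tilde T(x)-2\Phi(|x-y|/2)\Big]\le C_0\delta,\tag{5.2}$$
where $C_0$ is chosen by (5.1) so that $T_{m'}\le C_0\delta$ on $D_0^{4\delta}$.

Suppose not, and let $(x_0,y_0)$ attain the maximum. Write
$$\rho=|x_0-y_0|/2,\qquad t=T_m(x_0),\qquad t'=T_{m'}(y_0)\wedge t_* .$$
Then $\rho\le C\delta^3$, $y_0\notin D_0^{4\delta}$, $x_0\notin D_0^{3\delta}$, and $t\le t_*$.

*The points are not too close.* Let $r$ be $\max(\rho,m^{-1/2})$, rounded up to a multiple of $1/m$. By maximality, $T_m\ge t-2\Phi(2r)$ at the sites of $B(x_0,r)$. Lemma 2.5(b), with $q=C\delta^{-d}/r$, gives $3\Phi(2r)\ge cr^{1+\eta}\delta^{d\eta}$. So $r\ge\delta^C$, and therefore $\rho\ge\delta^C$.

*A common test domain.* Let $o$ be the midpoint of $x_0$ and $y_0$, and let $\nu=(y_0-x_0)/(2\rho)$. Let $\Omega$ be the union of all balls $B(x,r)$, with $x\in m^{-1}\mathbb Z^d$, such that
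$$(1+\delta)\tilde T(x)+\Phi(r)\le(1+\delta)t+\Phi(\rho).$$
This set lies in a fixed ball. It contains $B(x,\rho)$ for every site $x$ that is occupied at time $t$ or lies in $D_0^{2\delta}$. Convexity gives $2\Phi((r+r')/2)\le\Phi(r)+\Phi(r')$. Hence, by maximality, for $y\in m'^{-1}\mathbb Z^d$,
$$\operatorname{dist}(y,\Omega)\le r'<\rho\quad\Longrightarrow\quad T_{m'}(y)\le t'-\Phi(\rho)+\Phi(r').\tag{5.3}$$
Taking $y=y_0$ shows that $\Omega$ misses $B(y_0,\rho)$. Since $\Omega\supset B(x_0,\rho)$, it has tangent balls on both sides at $o$.

Let $w=w[\Omega]$ and $z_o=(o-x)\cdot\nu$. A radial barrier gives $w\le\delta^{-C}\operatorname{dist}(\cdot,B(y_0,\rho))$ on $B(y_0,2\rho)$. Put $r=\ell^{2/3}$ and $e=r^2/\rho$. In $B(o,r)$, the function $w$ is at most $\delta^{-C}r$. It is at most $\delta^{-C}e$ where $z_o\le e$, and it is harmonic where $z_o>e$.

On the half-ball $B(o-e\nu,r/2)\cap\{z_o>e\}$, it is therefore within $\delta^{-C}e$ of a nonnegative harmonic function that vanishes on the flat side. Odd reflection and Taylor's theorem give $q\in[0,\delta^{-C}]$ with
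$$|w-q(z_o)_+|\le\delta^{-C}(e+\ell^2/r)\le\delta^{-C}\ell^{4/3}\qquad\text{on }B(o,2\ell).\tag{5.4}$$
For $|a|\le\rho$, Harnack's inequality in the source variable of the Green function gives
$$w[\Omega-a](x)=(1+O(\delta^2))\,w(x+a)\qquad\text{outside }D_0^{2\delta}.\tag{5.5}$$

*The first process cannot be too fast.* The $h$-neighborhood of its cluster at time $t$ lies in $\Omega-(\rho-h)\nu$. Put $z=(x_0-x)\cdot\nu$. Lemma 5.1(i), (5.4), and (5.5) show that on $\bar B(x_0,\ell)$,
$$u_t\le(1+C\delta^2)qz_++\delta^{-C}\ell^{4/3}\le q_1(z_++\delta^2\ell),\qquad q_1:=(1+C\delta^2)q+\ell^{1/4}.$$
Put $l=L/m$, and define $s$ by $(1+\delta)(t-s)=\Phi(\rho+l)-\Phi(\rho)$. Since $\Omega$ misses $B(y_0,\rho)$, the cluster misses $B(y_0,2\rho)$ at time $t$ and $B(y_0,2\rho+l)$ at time $s$.

As $\ell\le\delta^2\rho$, the hypotheses of Proposition 4.1(i) hold at $x_0$ with $\varepsilon=\delta^2$. If $s<0$, they hold from time $0$ instead, which only strengthens the conclusion. We obtain
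$$\frac{\Phi'(\rho)}{1+\delta}\ge\frac{1-C\delta^2}{\chi(\nu)q_1^\eta}.\tag{5.6}$$
Since $\Phi'(\rho)\le C\delta^{-3}$, this forces $q_1\ge\delta^C$. Hence $q\ge\delta^C$ and $q_1=(1+O(\delta^2))q$.

*The second process cannot be too slow.* Let $l'$ be the analogue of $l$ at resolution $m'$, and put $s'=t'-\Phi(\rho)+\Phi(\rho-l')$. Note that $s'\ge M>0$. By (5.3), the second cluster at time $s'$ contains all sites within $\rho-l'$ of $\Omega$. So it contains the sites of $B(x_0,2\rho-l')$, and those within $h$ of $\Omega+(\rho-2h)\nu$.

Put $z'=(y_0-x)\cdot\nu$. By Lemma 5.1(ii), (5.4), and (5.5), its pressure on $\bar B(y_0,\ell)$ is at least $(1-C\delta^2)q(z'-\delta^2\ell)$. Since $T_{m'}(y_0)\ge t'$, Proposition 4.1(ii) gives
$$\Phi'(\rho)\le\frac{1+C\delta^2}{\chi(\nu)q^\eta}.$$
Together with (5.6), this says $1+\delta\le1+C\delta^2$. The contradiction proves (5.2).

By (5.2) and symmetry,
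$$|T_m(x)\wedge t_*-T_{m'}(y)\wedge t_*|\le Cm^{-\gamma}\qquad\text{whenever }|x-y|\le cm^{-4\gamma}.$$
Fix one good realization at each large dyadic resolution. These form a uniformly Cauchy sequence with a continuous limit, and every good realization at resolution $m$ is within $Cm^{-\gamma}$ of that limit. The limits for different $t_*$ are consistent and define $T$. Step 1 shows that $T$ is finite, vanishes exactly on $D_0$, and tends to infinity. Decreasing $\gamma$ removes the constant.

*Step 3.* Finally, we verify (3.1), using a sequence of good realizations.

Assume the hypotheses of (V1). For large $a$, the function $T-\varphi$ has a strict local minimum at $x_0$, where $\varphi=-z/v-a|x-x_0|^2$. Let $x_m\to x_0$ minimize $T_m-\varphi$ over the sites of a fixed small neighborhood. Write $\nabla\varphi(x_m)=\nu_m/v_m$ with $|\nu_m|=1$, and put $z_m=(x_m-x)\cdot\nu_m$. In that neighborhood,
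$$T_m(x)\ge T_m(x_m)-z_m/v_m-a|x-x_m|^2.\tag{5.7}$$

Fix $\varepsilon\le\varepsilon_0$. Choose a fixed $\ell$ so small that $\varepsilon/\ell>2av$ and that $w_{t+}<q(z_++\varepsilon\ell/2)$ for $|x-x_0|\le2\ell$. The functions $w_s$ are upper semicontinuous and decrease to $w_{t+}$. By compactness, the same strict bound holds for some $w_{t_1}$ with $t_1>t$.

For large $m$, the cluster at time $T_m(x_m)$ lies in a fixed compact subset of $\{T<t_1\}$. Lemma 5.1(i) bounds its pressure by $q((z_m)_++\varepsilon\ell)$ on $\bar B(x_m,\ell)$. By (5.7), Proposition 4.1(i) applies with $s=T_m(x_m)-l/v_m$. It gives $v_m\le(1+C\varepsilon+o(1))\chi(\nu_m)q^\eta$. Let $m\to\infty$ and then $\varepsilon\to0$.

For (V2), take $\varphi=-z/v+a|x-x_0|^2$ and use maximizers, which reverses (5.7) and the sign of $a$. For small $\ell$, the set $\{|x-x_0|\le2\ell,\ z\ge\varepsilon\ell/2\}$ is a compact subset of $\{T<t\}\setminus D_0$. On it, $w_{t_1}\to w_t$ uniformly as $t_1\uparrow t$. For fixed $t_1<t$ and large $m$, the cluster at time $s$ contains all sites in a fixed neighborhood of $\{T<t_1\}$. Lemma 5.1(ii) therefore gives $u_s\ge q(z_m-\varepsilon\ell)$ on $\bar B(x_m,\ell)$, and Proposition 4.1(ii) finishes the proof. ∎

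## 6 Proof of Theorem 3.2

*Step 1: existence of the shape.* Let $\mu=\delta_0$ and $\beta=1+(d-1)\eta$. The process at resolution $m$ is the process at resolution $1$, sped up by the factor $m^{(d-1)\eta}$. We may therefore couple all resolutions so that $T_m(x)=m^{-\beta}\tau(\lfloor mx\rfloor)$, where $\tau$ refers to resolution $1$. Hence $T$ is homogeneous of degree $\beta$.

Theorem 3.1 and the Borel–Cantelli lemma, applied along dyadic $m$, give almost surely
$$\tau(x)=(1+O(|x|^{-\gamma}))\,T(x).$$
Put $D=\{T\le1\}$. For large $r$, the cluster at time $r^\beta$ lies between the lattice points of $(r-Cr^{1-\gamma})D$ and of $(r+Cr^{1-\gamma})D$. We show next that $D$ is convex. It follows that this cluster has $(1+O(r^{-\gamma}))|D|r^d$ sites. The inclusions of the theorem then hold with $\mathcal K=|D|^{-1/d}D$ and a smaller $\gamma$.

*Step 2: convexity.* We compare $D$ with its convex hull, a method used for Bernoulli problems in [HS]; see also [FS]. We need the theorem of Gabriel and Lewis [G, Le] that the capacitary potential of a convex ring has convex superlevel sets. Shrinking the inner set to a point gives the same statement for the Green function of a bounded convex domain.

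Let $Q$ be the $\rho$-neighborhood of the convex hull of $D$, and let $g=w[Q]$. The boundary of $Q$ is $C^{1,1}$, so $g$ is $C^1$ up to it, with nonzero gradient. Let $a^\beta$ be the maximum of $T$ on the closure of $Q$, so that $Q\subset aD$. It is attained at some $y\in\partial Q$, with outer normal $\nu$. Put $b=\max_{x\in D}x\cdot\nu$.

The gauge of $Q/a$, raised to the power $\beta$, touches $T$ from above at $y/a$. Also $w_1(x)\ge a^{d-2}g(ax)$. So (V2) gives
$$\chi(\nu)\big(a^{d-1}|\nabla g(y)|\big)^\eta\le\frac{b+\rho}{a\beta}.\tag{6.1}$$

The point $y$ is a convex combination of points $x_i+\rho\nu$, with $x_i\in D$ and $x_i\cdot\nu=b$. Convexity of the superlevel sets gives $g(y-s\nu)\ge\min_ig(x_i+\rho\nu-s\nu)$. Letting $s\downarrow0$, we find an $i$ with $|\nabla g(x_i+\rho\nu)|\le|\nabla g(y)|$.

The function $(x\cdot\nu/b)_+^\beta$ touches $T$ from below at $x_i$. Moreover, $\{T<s\}\subset s^{1/\beta}(Q-\rho\nu)$. By scaling and Harnack's inequality in the pole, $w_{1+}(x)\le(1+C\rho)g(x+\rho\nu)$ near $x_i$. So (V1) gives
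$$b/\beta\le\chi(\nu)\big((1+C\rho)|\nabla g(y)|\big)^\eta .$$
With (6.1), this yields $a^\beta\le1+C\rho$. Letting $\rho\to0$ shows that $D$ contains its convex hull.

*Step 3: no corners and no facets.* Since $D$ is convex, scaling gives $w_{1+}=w_1$. Suppose $x_0\in\partial D$ has two supporting hyperplanes, one with normal $\nu$. Then $D$ lies in a wedge of opening less than $\pi$ whose edge contains $x_0$, so $w_1=o(|x-x_0|)$. Now (V1) applies with $v=x_0\cdot\nu/\beta>0$ and every $q>0$, which is impossible. Supporting hyperplanes are therefore unique, and $\partial D$ is $C^1$.

Suppose $\partial D$ contains an open piece of the hyperplane $\{x\cdot\nu=b\}$. Near this piece, $T=(x\cdot\nu/b)^\beta$, and $w_1$ is analytic up to the boundary by reflection. By (V1) and (V2), $|\nabla w_1|$ equals a constant $q$ on the piece. So $w_1$ has the same Cauchy data as $q(b-x\cdot\nu)$. By analytic continuation, the two agree on $\operatorname{int}D\setminus\{0\}$. This contradicts the pole of $w_1$ at the origin. ∎

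## 7 Directions for further research

Our exponent $\gamma$ is small, and for IDLA it does not improve the bounds of [JLS1, D1] in their settings. We expect the true fluctuations to be at most logarithmic for every $\eta>0$. We also expect their planar averages to have Gaussian limits, as in [JLS2, D2]. We prove neither statement. A first step would be to show that $\chi$ is differentiable, so that (3.1) can be linearized.

We also have no formula for $\chi$. It seems likely that the limit shape of (1.1) is a ball only when $\eta=1$, and that it approaches the Eden shape as $\eta\to0$. Strict convexity for $d\ge3$ remains open.

## A Appendix: speed bounds

We prove Lemma 2.5 by induction on scales. Fix $\nu$, and now write $z(x,t)=t-x\cdot\nu$. The *$L$-cell* is the growth in $B(0,2L)$ during $[-L,L]$ with boundary values $z_+$ and initial cluster $\{z(\cdot,-L)>0\}$. Let $\sigma_L$ be the time at which the origin joins it, or $\infty$ if it does not. Translating in space and time gives a cell *centered* at $(y,s)$.

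**Lemma A.1.** *There are $\lambda_-,\lambda_+,b>0$ such that, for all large $L$ and all $\nu$,*
$$\mathbb P_{\lambda_-}[\sigma_L\le L^{3/4}]\le e^{-L^b},\qquad\mathbb P_{\lambda_+}[\sigma_L\ge-L^{3/4}]\le e^{-L^b}.$$

*Proof.* Let $b=1/(64+64\eta)$, and let $L_0$ be large. For $L\in[L_0,L_0^2]$, all rates are uniformly bounded. Along a lattice path from an initial site of pressure at least $1$ to the origin, the successive rates are uniformly positive. So both bounds hold in this range if $\lambda_-\le1$ is small and $\lambda_+$ is large. It remains to pass from $L$ to $R=L^2$, with constants that do not depend on $\lambda_\pm$.

Treat the two bounds separately. Call $(y,s)\in B(0,2R)\times(\mathbb Z\cap[-2R,2R])$ *bad* if the unlikely event occurs in the $L$-cell centered there. Cells more than $2L$ apart in time are independent. With $n=\lceil L^{1/8}\rceil$, the probability of $n$ bad pairs so separated is at most
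$$(CR^{d+1}e^{-L^b})^n\le e^{-n}.$$
Exclude this event. The set $I$ of times within $2L$ of a bad time then has length at most $CL^{9/8}$.

Put $g(t)=|I\cap[-R,t]|$ and $V=L^{1/8}$, and define
$$\psi=\frac{|x|^2-dz^2+4dRz}{R^2}-\frac12,\qquad\phi^+=z+4R^{3/4}\psi+Vg,\qquad\phi^-=z-4R^{3/4}\psi-2g .$$
These functions are discrete harmonic in $x$. In the $R$-cell, $\psi$ is bounded, the first derivatives of $R^{3/4}\psi$ are $O(L^{-1/2})$, and $Vg=o(R^{3/4})$. Moreover,
$$\psi\ge1/4\quad\text{if }z\ge-R^{4/5}\text{ and either }|x|\ge2R-3L\text{ or }t\le-R+3L.\tag{A.1}$$
Indeed, $|x|\ge(1-o(1))R$ in both cases. Thus $\phi^-\le z_+\le(\phi^+)_+$ on the lateral boundary and at the initial time.

*The first bound.* We claim that the cluster of the $R$-cell stays in $\{\phi^+>0\}$. Since $\phi^+$ increases in time, a first failure means that a site $y$ joins at a time $t_0$ with $\phi^+(y,t_0)\le0$. Before $t_0$, the maximum principle gives $p\le(\phi^++2)_+$.

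As $g$ is nondecreasing, there is an integer $s$ with $0\le t_0-s\le C\sqrt L$ such that
$$p_t(x)\le(t-s-(x-y)\cdot\nu)_+\qquad\text{on }\bar B(y,2L)\times[s-L,t_0),$$
wherever $p$ is defined. If this region is not contained in the $R$-cell, then (A.1) gives $z(y,t_0)\le-R^{3/4}$. The boundary and initial data of the $R$-cell then vanish on the region. In either case, comparison on the intersection shows that $y$ joins the $L$-cell centered at $(y,s)$ by time $t_0$. So $(y,s)$ is bad, and $[t_0-L,t_0]\subset I$.

On that interval, $\phi^+(x,t)\le2|x-y|-V(t_0-t)$ for $t\ge-R$. Let $k=\lfloor L^{1/(16+16\eta)}\rfloor$. The ball $B(y,k)$ is vacant at time $\max(-R,t_0-2k/V)$, and $p\le Ck$ on $\bar B(y,k)$ before $t_0$. So $y$ and its ancestors form a chain of $k$ points, with marks at most $Ck^\eta$, within a time $2k/V$.

By (2.1), this has probability at most $(Ck^\eta/V)^k\le e^{-k}$ for a given site and a given interval of length $4k/V$. A union bound shows that the claim fails with probability at most $e^{-n}+e^{-k/2}\le e^{-R^b}$. Finally, $\phi^+(0,R^{3/4})=(-1+o(1))R^{3/4}<0$, so the claim implies $\sigma_R>R^{3/4}$.

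*The second bound.* We claim that the cluster contains $\{\phi^->0\}$. Otherwise, at the infimum $t_0$ of the failure times, there is a vacant site $y$ with $\phi^-(y,t_0)=0$, and $\phi^-(y,t)>0$ for some times $t\downarrow t_0$. Up to time $t_0$ we have $p\ge\phi^-$. Hence there is an integer $s$ with $0\le s-t_0\le C\sqrt L$ such that
$$p_t(x)\ge(t-s-(x-y)\cdot\nu)_+\qquad\text{on }\bar B(y,2L)\times[s-L,t_0].$$
If this region is not contained in the $R$-cell, then (A.1) gives $z(y,t_0)\ge R^{3/4}$. The boundary and initial data of the $R$-cell then dominate the small cell, whose pressure is $O(L)$.

By comparison, $(y,s)$ is bad, so $t_0$ lies in the interior of $I$. But $\phi^-$ decreases in time on $I$, a contradiction. Since $\phi^-(0,-\frac32R^{3/4})=(\frac12+o(1))R^{3/4}>0$, we conclude that $\sigma_R<-R^{3/4}$. ∎

*Proof of Lemma 2.5.* Round $q$ to a power of $2$, downward in (a) and upward in (b). Put $L=r^{1/4}$. We will use rescaled $L$-cells whose normals lie in a $1/L$-net and whose center times lie in $v^{-1}\mathbb Z$, for speeds $v$ determined by $q$. There are polynomially many of these, so w.o.p. none has the unlikely event of Lemma A.1.

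(a) Put $q'=cq$. Whenever $t\ge s$, $1\le\rho\le r$, and $B(y,\rho)\subset A_t$, we have
$$p_t(x)\ge q'(\rho+1-|x-y|)\qquad\text{on }B(y,\rho).\tag{A.2}$$
This is (H1), or the corresponding Green function bound in the case of a point source. So each vacant site of $\partial B(y,\rho)$ has rate at least $cq^\eta$.

W.o.p., every relevant site has a point with a smaller mark in every relevant interval of length $r^{1/4}q^{-\eta}$. Since $\bar B(y,\rho)\supset B(y,\rho+c)$, the ball $B(y,\sqrt r)$ is full by time $s+Cr^{3/4}q^{-\eta}$.

From then on, let $\rho(t)$ grow from $\sqrt r/2$ to $r$ at speed $v=q'^\eta/\lambda_+$. Suppose the sphere first meets a vacant site $x_0$ at time $t_0$. Then $\rho(t_0)\ge\sqrt r=L^2$. Let $\nu$ be a net point nearest to the direction of $x_0-y$. By (A.2), during the preceding time $2L/v$,
$$p_t(x)\ge q'\big(v(t-t_0)-(x-x_0)\cdot\nu-C\big)_+\qquad\text{on }\bar B(x_0,2L).$$
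By scaling and comparison, one of our cells of intensity $\lambda_+$ has $\sigma_L\ge-C$. This has been excluded, so $B(y,r)$ fills within a further time $r/v$.

(b) Put $q'=Cq$. Starting at time $s$, let $\rho$ shrink from $r/2$ to $r/4$ at speed $v=q'^\eta/\lambda_-$. If $t-s<r/(4v)$, there is a first time $t_0\le t$ at which a site $x_0\in B(y,\rho(t_0))$ joins. It lies within distance $1$ of the sphere.

Let $\nu$ be a net point nearest to the direction of $y-x_0$. By (H2), for $s\le t'<t_0$,
$$p_{t'}(x)\le q'\big(v(t'-t_0)-(x-x_0)\cdot\nu+C\big)_+\qquad\text{on }\bar B(x_0,2L).$$
Compare with the corresponding cell. If that cell begins before time $s$, start the comparison at time $s$, when $B(x_0,2L)$ is vacant. We find a cell of intensity $\lambda_-$ with $\sigma_L\le C$, which has been excluded. Hence $t-s\ge r/(4v)$. ∎
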